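# Compact induction, types and Hecke algebras for all reductive $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a non-archimedean local field. We prove that every irreducible cuspidal representation of $G$ is compactly induced from an open subgroup that is compact modulo the centre. We also prove that every Bernstein block has a type, and that the Hecke algebra of this type is a twisted extended affine Hecke algebra. There is no hypothesis on the group or on the residual characteristic.

## 1. Introduction

Let $F$ be a non-archimedean local field of residual characteristic $p$, and let $G$ be the group of $F$-points of a connected reductive $F$-group. The theory of types [BK2] has three basic problems:

1. Show that every irreducible cuspidal representation is compactly induced. This is the *compact induction conjecture*.
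2. Find a type for every Bernstein block.
3. Determine the Hecke algebras of these types.

### Previous results

- All three problems are solved for $\mathrm{GL}_N$ and its inner forms [BK1, BK3, SS], and in depth zero [Mo1, Mo2, MP2].
- For classical groups with $p\neq2$, Stevens [St] solved the first problem. Miyauchi and Stevens [MS] solved the second, and the third for maximal Levi subgroups. For quaternionic forms see [SY].
- If $G$ splits over a tame extension and $p$ does not divide the order of the Weyl group, the first two problems are solved by work of Yu, Kim, Kim–Yu and Fintzen [Yu, Ki, KY, Fi]. Adler, Fintzen, Mishra and Ohara [AFMO] solved the third in this case.
- Weissman [We] solved the first problem in relative rank one, for all $p$.

For small $p$ there are further constructions that are not known to be exhaustive [FS, LNY]. The conjecture is recorded as open in [JW, LNY]. For other coefficient fields see [HV]. Without using types, Heiermann [He] described the blocks of classical groups by Hecke algebras, and Solleveld [So] described the finite length objects of an arbitrary block by graded Hecke algebras.

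### New results

We solve the three problems for all $G$ and all $F$. For a point $x$ of the enlarged building, let $G_{[x]}$ be the stabilizer of its image in the reduced building. This group is open and compact modulo the centre. A representation of $G$ is *cuspidal* if all its proper Jacquet modules vanish.

**Theorem A.** *Let $C$ be any field of characteristic different from $p$. Every irreducible cuspidal smooth $C$-representation of $G$ is isomorphic to $\operatorname{c-Ind}_{G_{[x]}}^G W$ for some $x$ and some irreducible representation $W$ of $G_{[x]}$.*

**Theorem B.** *Let $M$ be a Levi subgroup of $G$ and $\sigma$ an irreducible cuspidal complex representation of $M$. There are a compact open subgroup $J\subset G$, an irreducible representation $\lambda$ of $J$, and an $[M,\sigma]_M$-type $(J\cap M,\rho)$ such that*
$$\operatorname{Hom}_J(\lambda,V)\cong\operatorname{Hom}_{J\cap M}(\rho,V_N),$$
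*naturally in the smooth representation $V$, for every parabolic subgroup $MN$ with Levi factor $M$. The pair $(J,\lambda)$ is an $[M,\sigma]_G$-type.*

**Theorem C.** *For this type,*
$$\operatorname{End}_G(\operatorname{c-Ind}_J^G\lambda)\cong\mathcal H(\mathcal W_{\rm aff},q)\rtimes\mathbb C[\Omega,\mu].$$
*Here $\mathcal W_{\rm aff}$ is a possibly trivial affine Weyl group, and the parameters $q_s>1$ are integral powers of $p$. The group $\Omega$ acts on the Coxeter system preserving $q$, and $\mu$ is a $2$-cocycle on $\Omega$. Hence every Bernstein block of $G$ is equivalent to the category of all right modules over such an algebra.*

We do not parametrize the inducing data or compute $q_s$ and $\mu$. Also, $\lambda$ need not be trivial on $J\cap N$, so we do not claim that $(J,\lambda)$ is a cover in the strict sense of [BK2].

### Method

We replace semisimple strata and generic characters by a condition on arbitrary irreducible representations of Moy–Prasad groups. The condition says that fixed vectors under a unipotent radical force fixed vectors under an opposite one. It is modelled on Serre's complete reducibility [Se]. We call a representation *polystable* if the condition holds at every level of the filtration.

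Polystable representations intertwine only along lines in the building (§4). They are stable under passage from a Levi subgroup to $G$ (§5). They occur at level $0+$ in every irreducible representation (§6), by a minimization in the spirit of [MP1]. An analogue of the Howlett–Lehrer theorem [HL] then relates them to Jacquet modules (§7). The use of generic points follows [KY], and §8 follows the pattern of [Mo1, AFMO].

## 2. Notation and facts about the building

Representations are smooth, over a field $C$ of characteristic different from $p$. Representations of pro-$p$ groups are then semisimple. For a pro-$p$ group $K$ and $\theta\in\operatorname{Irr}(K)$, let $e_K$ and $e_\theta$ be the projectors onto the fixed vectors and onto the $\theta$-isotypic part.

The notation $P=MN$ denotes a parabolic subgroup with a Levi decomposition, and $\bar P=M\bar N$ is its opposite. We write $U_Q$ for the unipotent radical of a parabolic subgroup $Q$.

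Let $\mathcal B(G)$ be the enlarged building, with a $G$-invariant metric. For a Levi subgroup $M$, let $\mathcal B(M)\subset\mathcal B(G)$ be the union of the apartments of the maximal split tori of $M$. Let $A_M$ be the split centre of $M$. Then $\mathfrak a_M=X_*(A_M)\otimes\mathbb R$ acts on $\mathcal B(M)$ by translations. For $v\in\mathfrak a_M$, let $P(v)\supset M$ be the parabolic subgroup given by the roots that are non-negative on $v$.

Let $G_x$ be the compact open stabilizer of $x$. Let $G_{x,s}$, for $s>0$, be the Moy–Prasad groups, and put $G_{x,s+}=\bigcup_{t>s}G_{x,t}$. **We put $G_{x,0}=G_x$**, the full stabilizer. For $x\in\mathcal B(M)$ put $M_{x,s}=M\cap G_{x,s}$, and similarly define $M_x$ and $M_{x,s+}$.

We use the following standard description [BT, MP1, MP2, KP]. For $s>0$, the groups $G_{x,s}$ are open normal pro-$p$ subgroups of $G_x$. They depend equivariantly on $x$ and shrink to $1$. They are left continuous in $s$, with a discrete set of jumps.

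If $x$ lies in the apartment of a maximal split torus $S$, then $G_{x,s}$ has a product decomposition along the roots of $S$. Its factor in $Z_G(S)$ depends only on $s$. Its root factors are generated by the affine root groups $U_\psi$ with $\psi(x)\ge s$. For $Q\supset S$, the group $U_Q\cap G_x$ has the same description with $s=0$.

We record the consequences that we need. They also hold in every Levi subgroup with its induced filtration, so everything below applies to Levi subgroups too. Let $x\in\mathcal B(M)$.

**(F1)** Call a compact open subgroup $K$ *$M$-adapted* if $K=(K\cap\bar U)(K\cap L)(K\cap U)$ for all opposite parabolics $LU$, $L\bar U$ with $L\supset M$. The groups $G_{x,s}$ ($s>0$) and $M_{x,s}G_{x,s+}$ ($s\geq0$) are $M$-adapted. Finite intersections of $M$-adapted groups are $M$-adapted.

**(F2)** Let $v\in\mathfrak a_M$, $y=x+v$ and $P(v)=LU$ with $L\supset M$. For $s\ge0$,
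$$L_{x,s}=L_{y,s},\qquad U\cap G_{x,s}\subset G_{y,s+},\qquad \bar U\cap G_{y,s}\subset G_{x,s+}.$$
If $v$ is small, then $G_{y,s+}=G_{x,s+}(U\cap G_{x,s})$. This group meets $L$ and $\bar U$ in the same subgroups as $G_{x,s+}$ does.

**(F3)** If $s>0$ is not a jump at $x$, then $G_{y,s}=G_{x,s}$ for all $y$ near $x$. For $y$ near $x$, every $\mathcal B(L)$ containing $y$ contains $x$, because $x$ lies in the closure of the facet of $y$.

**(F4)** Call parabolics $Q,Q'$ *$x$-opposite* if they are opposite and $x\in\mathcal B(Q\cap Q')$.

- The $x$-opposites of $Q$ form one non-empty orbit under $U_Q\cap G_x$.
- Conjugating one of two $x$-opposite parabolics by an element of $G_{x,0+}$ keeps them $x$-opposite, by (F1).
- If $M$ is a minimal Levi subgroup, every parabolic is $x$-opposite to one containing $M$. This follows from the Iwasawa decomposition and the previous statement, applied at a nearby point of an open alcove, together with (F3).

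**(F5)** For $s\ge0$, call $x$ *$s$-generic for $M$* if $\psi(x)\notin\{0,s\}$ for every affine root $\psi$ whose gradient is not a root of $M$. This excludes a locally finite family of hyperplanes in $x+\mathfrak a_M$. For such $x$:

- $G_{x,s}=M_{x,s}G_{x,s+}$ if $s>0$;
- $M_xG_{x,0+}$ contains the parahoric subgroup of $x$, and hence contains $U_Q\cap G_x$ for every $Q$;
- $G_{y,s+}=M_{y,s+}G_{x,s+}$ for all $y\in\mathcal B(M)$ near $x$.

## 3. Split representations

In this section the compact groups are pro-$p$, or else $C=\mathbb C$. Fix opposite parabolics $P=MN$ and $\bar P$. Let $K=K^-K^0K^+$ be a compact open subgroup, where $K^-=K\cap\bar N$, $K^0=K\cap M$ and $K^+=K\cap N$.

Call $\theta\in\operatorname{Irr}(K)$ *split* for $(P,\bar P)$ if $\theta^{K^+}\ne0$ and $\theta^{K^-}\neq0$. The correspondence in the next lemma is a known form of parahoric induction; see [Da, §2] and [CMO].

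**Lemma 1.**

(a) *If $\theta$ is split, then $\theta^{K^+}$ and $\theta^{K^-}$ are irreducible $K^0$-modules, and $e_{K^-}$, $e_{K^+}$ give isomorphisms between them. The map $\theta\mapsto\theta^{K^+}$ is a bijection from the split representations to $\operatorname{Irr}(K^0)$. We denote its inverse by $I_K$, or by $I$.*

(b) *Let $K_1=K_1^-K_1^0K_1^+\subset K$. If $\vartheta_1\in\operatorname{Irr}(K_1^0)$ occurs in $\vartheta\in\operatorname{Irr}(K^0)$, then $I_{K_1}(\vartheta_1)$ occurs in $I_K(\vartheta)$.*

(c) *Suppose moreover that $K_1^0=K^0$ and $K_1^+=K^+$. Then $I_{K_1}(\vartheta)$ is the only $K_1$-constituent of $I_K(\vartheta)$ with $K^+$-fixed vectors, and it occurs once. The same holds with $-$ in place of $+$.*

(d) *If $n\in N$ normalizes $K$, and $\theta$ is split for both $(P,\bar P)$ and $(P,n\bar Pn^{-1})$, then ${}^n\theta\cong\theta$.*

(e) *Let $V$ be a $K$-module and $R\subset e_{K^+}e_{K^-}V$ a $K^0$-submodule. The $K$-span of $R$ has split constituents, and its space of $K^+$-fixed vectors is $R$.*

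*Proof.* (a) Let $R\subset\theta^{K^+}$ be a non-zero $K^0$-submodule. Then $K^-R$ spans $\theta$, so $e_{K^-}R=\theta^{K^-}\ne0$. Since this holds for every such $R$, the map $e_{K^-}$ is injective on $\theta^{K^+}$ and that module is irreducible. The argument is symmetric in the two signs.

Let $\vartheta\in\operatorname{Irr}(K^0)$. Mackey's formula has a single term here and gives
$$\operatorname{Hom}_K\big(\operatorname{Ind}_{K^0K^+}^K\vartheta,\ \operatorname{Ind}_{K^0K^-}^K\vartheta\big)\cong\operatorname{End}_{K^0}(\vartheta).$$
The right side is a division algebra, so all non-zero maps on the left have the same image. Thus the two induced representations have exactly one common constituent. This proves the bijection.

(b) The operator $e_{K^-}e_{K^+}e_{\vartheta_1}=e_{K^-}\big(e_{K_1^-}e_{K_1^+}e_{\vartheta_1}\big)e_{K^+}$ is non-zero on $I_K(\vartheta)$. So the bracket is non-zero on some $K_1$-constituent, which must be $I_{K_1}(\vartheta_1)$.

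(c) This follows from (b) and the irreducibility of $I_K(\vartheta)^{K^+}$.

(d) Both $\theta$ and ${}^n\theta$ are split for $(P,n\bar Pn^{-1})$. Their $K^+$-fixed vectors are isomorphic $(K\cap P)$-modules, since $n$ acts trivially on $(K\cap P)/K^+$. Apply (a).

(e) The operator $e_{K^+}e_{K^-}$ kills the non-split constituents of $V$, which gives the first assertion. Write $R=e_{K^+}R'$ with $R'\subset V^{K^-}$ a $K^0$-submodule. The $K$-span of $R'$ is its $K^+$-span. It contains $R$, and its space of $K^+$-fixed vectors is $R$. ∎

**Lemma 2.** *Let $K$ be $M$-adapted. The property of being split for $(P,\bar P)$ depends only on $M$, and so does the class of $\theta_M:=\theta^{K\cap N}$. We then call $\theta$ $M$-split. For $L\supset M$, the representation $\theta$ is $M$-split if and only if it is $L$-split and $\theta_L$ is $M$-split. In that case $(\theta_L)_M\cong\theta_M$.*

*Proof.* Let $P\subset Q=LU$ with $L\supset M$. Take fixed vectors in stages and use Lemma 1(a). This shows that $\theta$ is split for $(P,\bar P)$ if and only if it is split for $(Q,\bar Q)$ and $\theta^{K\cap U}$ is split for $(P\cap L,\bar P\cap L)$.

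If $P'=MN'$ is adjacent to $P$, we can choose $Q\supset P,P'$ with $P'\cap L=\bar P\cap L$. The conditions for $P$ and $P'$ then agree, and $\theta^{K\cap N}\cong\theta^{K\cap N'}$. Any two parabolics with Levi factor $M$ are joined by a chain of adjacent ones. ∎

When we call a representation of $G_{x,s}$ $M$-split, it is understood that $x\in\mathcal B(M)$.

**Lemma 3.** *Let $K_1=K_1^-K^0K_1^+$ with $K^+\subset K_1^+$ and $K_1^-\subset K^-$. In a representation of a group containing $K$ and $K_1$, let $X$ be a $K$-submodule isomorphic to $I_K(\vartheta)$. Let $X_0\subset X$ be its unique $(K\cap K_1)$-submodule isomorphic to $I_{K\cap K_1}(\vartheta)$. Then*
$$e_{K_1^+}X\ne0\iff e_{I_{K_1}(\vartheta)}X_0\neq0 .$$

*Proof.* Let $Y$ be the $K_1$-span of $X_0$, which is also its $K_1^+$-span. Since $X^{K^+}\subset X_0$, we have $Y^{K_1^+}=e_{K_1^+}X_0=e_{K_1^+}X$. Every constituent of $Y$ contains $I_{K\cap K_1}(\vartheta)$, so it contains $\vartheta$ among its $K_1^-$-fixed vectors. It therefore has $K_1^+$-fixed vectors if and only if it is $I_{K_1}(\vartheta)$. ∎

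## 4. Polystable representations and their intertwining

For a representation $W$ of a compact open subgroup $K\subset G$, put
$$D(W)=\{Q\subset G\text{ parabolic}: W^{K\cap U_Q}\ne0\}.$$
Call $W$ *cuspidal* if $D(W)$ contains no proper parabolic. For compact open subgroups of a Levi subgroup $M$, these notions refer to the parabolics of $M$.

**Definition.** Let $s>0$ and $\theta\in\operatorname{Irr}(G_{x,s})$.

- $\theta$ is *balanced* (at $x$) if every member of $D(\theta)$ is $x$-opposite to a member of $D(\theta)$.
- $\theta$ is *polystable* (at $x$) if, for all $t\ge s$, the constituents of $\theta|G_{x,t}$ are balanced.

These notions are invariant under conjugation and under translation of $x$ by $\mathfrak a_G$. By Clifford's theorem it suffices to test one constituent for each $t$. Trivial representations are polystable, and cuspidal ones are balanced. The definitions also apply to $G_{x,s+}$ for $s\geq0$, since this group equals $G_{x,t}$ for $t$ slightly larger than $s$.

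**Lemma 4.** *If $\theta$ is polystable and $M$-split, then $\theta_M$ is polystable.*

*Proof.* By Lemma 1(b) it suffices to prove the statement with "balanced" in place of "polystable". Fix $P=MN$, and let $P'\in D(\theta_M)$ have unipotent radical $N'$. Then $P'N\in D(\theta)$.

Choose an $x$-opposite $\bar P'$ of $P'$ in $M$. By (F4), $D(\theta)$ contains the conjugate of $\bar P'\bar N$ by some $nn'$ with $n\in N\cap G_x$ and $n'\in N'\cap G_x$. After changing $\bar P'$ we may assume $n'=1$. Then $n\bar Pn^{-1}\in D(\theta)$, so ${}^n\theta\cong\theta$ by Lemma 1(d). Hence $\bar P'\bar N\in D(\theta)$, and so $\bar P'\in D(\theta_M)$. ∎

A *frame* for a pair of points $(x,y)$ is a pair $(P,\bar P)=(P(v),P(-v))$ obtained by writing $y=x+v$ in some apartment. Since $U_P\cap G_x$ fixes $y$, (F4) shows that we still have a frame after replacing $\bar P$ by any $x$-opposite of $P$. Likewise we may replace $P$ by any $y$-opposite of $\bar P$. In particular:

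$(\dagger)$ *If $(Q,\bar Q)$ is a frame for $(x,y)$, with $x\in\mathcal B(M)$ and $Q\supset M$, then $y\in x+\mathfrak a_M$ and $Q=P(y-x)$.*

**Proposition 5.** *Let $s>0$, and let $\theta_x\in\operatorname{Irr}(G_{x,s})$ and $\theta_y\in\operatorname{Irr}(G_{y,s})$ be polystable. Suppose that $\omega\in\operatorname{Irr}(G_{x,s}\cap G_{y,s})$ occurs in both. Then there is a frame for $(x,y)$ for which $\theta_x$, $\theta_y$ and $\omega$ are all split. All three are then of the form $I(\vartheta)$ with the same $\vartheta$.*

*Proof.* Write $K_x=G_{x,s}$ and $K'_x=G_{x,s+}$, and similarly for $y$. Let $(LN,L\bar N)$ be any frame. By (F2), the group $K_x\cap K_y$ has the same $L$- and $N$-parts as $K_x$, and the same $L$- and $\bar N$-parts as $K_y$. So Lemma 1(c) applies to both inclusions, and the last assertion follows from the first.

If $\theta_x$ and $\theta_y$ are trivial, any frame works. We use descending induction through the jumps of the two filtrations, so we may assume the result at level $s+$. Choose successively:

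- a constituent $\omega_1$ of $\omega$ on $K_x\cap K_y'$;
- a constituent $\omega'$ of $\omega_1$ on $K'_x\cap K'_y$;
- a constituent $\theta_y'$ of $\theta_y|K'_y$ containing $\omega_1$;
- a constituent $\theta'_x$ of $\theta_x|K'_x$ containing $\omega'$.

By induction, $\theta_x'$, $\theta_y'$ and $\omega'$ are split for some frame $(P,\bar P)=(LN,L\bar N)$. The groups
$$K'_x\cap K'_y\subset K_x\cap K_y'\subset K'_y$$
have the same $L$- and $\bar N$-parts. Since $\omega_1$ contains $\omega'$, it has $(K'_y\cap\bar N)$-fixed vectors. So $\omega_1$ is split, by Lemma 1(c) applied to $\theta'_y$. But $K_x\cap N\subset K'_y$ by (F2). Hence $\omega$ has $(K_x\cap N)$-fixed vectors, and $P\in D(\theta_x)$.

Since $\theta_x$ is balanced, it is split for a frame $(P,\bar P_1)$. By Lemma 1(c), so is $\omega$. Hence $\bar P_1\in D(\theta_y)$.

Since $\theta_y$ is balanced, it is split for a frame $(P_1,\bar P_1)$. By Lemma 1(c), so is $\omega$. Hence $P_1\in D(\theta_x)$. As $\bar P_1\in D(\theta_x)$ too, all three representations are split for $(P_1,\bar P_1)$. ∎

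**Corollary 6.** *Let $\theta_x\in\operatorname{Irr}(G_{x,0+})$ and $\theta_y\in\operatorname{Irr}(G_{y,0+})$ be polystable. In a representation of a group containing $G_{x,0+}$ and $G_{y,0+}$, let $X$ be a submodule isomorphic to $\theta_x$ with $e_{\theta_y}X\neq0$. Then there is a frame $(Q,\bar Q)$ for $(x,y)$ such that*
$$e_{G_{y,0+}\cap U_Q}X\ne0,\qquad\text{and hence}\qquad e_{G_x\cap U_Q}X\neq0.$$

*Proof.* Choose an irreducible $(G_{x,0+}\cap G_{y,0+})$-submodule $X_0\subset X$ with $e_{\theta_y}X_0\ne0$. Apply Proposition 5 to its class, and then Lemma 3. The last assertion follows from $G_x\cap U_Q\subset G_{y,0+}$. ∎

## 5. From a Levi subgroup to $G$

We now prove the converse of Lemma 4. Say that $\theta\in\operatorname{Irr}(G_{x,s})$ is *controlled by $M$* if it is $M$-split and every member of $D(\theta)$ is $x$-opposite to a parabolic containing $M$. Such a $\theta$ is balanced, by Lemma 2.

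**Lemma 7.** *Let $s\ge0$, let $x$ be $s$-generic for $M$, and fix $P=MN$. Put $K=G_{x,s+}$ and $J=M_{x,s}K$. Let $W$ be a $J$-module such that*

- *every $K$-constituent of $W$ is controlled by some Levi subgroup of $M$;*
- *$W^{K\cap N}$ is a cuspidal representation of $M_{x,s}$.*

*Then every $Q\in D(W)$ contains $kMk^{-1}$ for some $k\in G_{x,0+}$.*

*Proof.* Put $U=U_Q$ and $K_Q=K(G_{x,s}\cap U)$. This is a pro-$p$ subgroup of $J$, by (F5). Choose a $K_Q$-constituent $\theta_Q$ of $W$ with $(G_{x,s}\cap U)$-fixed vectors. Choose a $K$-constituent $\theta$ of $\theta_Q$ with $Q\in D(\theta)$, and let $M'\subset M$ control $\theta$.

*Step 1: the choice of $k$.* The group $Q$ is $x$-opposite to some $\bar Q_0\supset M'$. Let $Q_0$ be the opposite of $\bar Q_0$ that contains $M'$. By (F4), $Q=uQ_0u^{-1}$ with $u\in U_{\bar Q_0}\cap G_x$. By Lemma 1(d), ${}^u\theta\cong\theta$. Thus $\theta$ is $M_1'$-split, where $M_1'=uM'u^{-1}$ is contained in $L:=Q\cap\bar Q_0$.

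By (F5), $u\in kM_x$ for some $k\in G_{x,0+}$. Let $P_1=M_1N_1$ be the conjugate of $P=MN$ by $k$. Then $M_1'\subset M_1$. We shall show that $M_1\subset Q$.

*Step 2: a fixed vector.* By (F2), $K_Q=G_{x+v,s+}$ for a small $v\in\mathfrak a_L$ with $P(v)=Q$. So $K_Q$ is $M_1'$-adapted, and it has the same $L$- and $U_{\bar Q_0}$-parts as $K$. Hence $\theta_Q$ is $L$-split and $(\theta_Q)_L=\theta_L$. By Lemma 2, $\theta_Q$ is $M_1'$-split.

The parabolic $(Q\cap M_1)N_1$ contains $M_1'$, so it belongs to $D(\theta_Q)$. Therefore $W^{K\cap N_1}$ has a non-zero vector fixed by $J\cap U\cap M_1$.

*Step 3: cuspidality.* Regard $W^{K\cap N_1}$ as a representation of the image of $J\cap P_1$ in $P_1/N_1$. We claim that it is cuspidal.

By (F1), $P_1=\bar nP\bar n^{-1}$ for some $\bar n\in\bar N\cap G_{x,0+}$, and $\bar n$ normalizes $J$ and $K$. So $J$ and $K$ have Iwahori decompositions for $(P_1,\bar P)$. All $K$-constituents of $W$ are $M$-split. Lemma 1(a) therefore gives maps
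$$W^{K\cap N_1}\hookrightarrow W^{K\cap\bar N}\xrightarrow{\ \sim\ }W^{K\cap N}.$$
They are equivariant for $J\cap P_1\cap\bar P$ and for $J\cap M$ respectively. The Levi subgroups $P_1\cap\bar P$ and $M$ give identifications $P_1/N_1\cong\bar P/\bar N\cong P/N$, which match the three compact groups that act. So the first module embeds in the last, which is cuspidal. This proves the claim.

By Step 2, the parabolic $Q\cap M_1$ of $M_1$ is not proper. ∎

**Proposition 8.** *Let $x\in\mathcal B(M)$ and $s>0$, and let $\vartheta\in\operatorname{Irr}(M_{x,s})$ be polystable. Then $\theta=I_{G_{x,s}}(\vartheta)$ is controlled by a Levi subgroup of $M$, and $\theta$ is polystable.*

*Proof.* The second assertion follows from the first, applied at all levels $t\geq s$, and from Lemma 1(b). We prove the first by induction on $\dim M$, for all $x$ and $s$.

*Case 1: $\vartheta$ is not cuspidal.* Being balanced, $\vartheta$ is $L$-split for some $L\subsetneq M$. By Lemma 4, $\vartheta_L$ is polystable, and $\theta=I(\vartheta_L)$ by Lemma 2. The induction hypothesis applies.

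*Case 2: $\vartheta$ is cuspidal.* We show that $M$ controls $\theta$. If $M$ is minimal, this is (F4). Otherwise trivial representations are not cuspidal. So there is a largest $t\ge s$ for which the constituents of $\vartheta|M_{x,t}$ are cuspidal. Let $\vartheta_t$ be one of them.

Decrease $s$ slightly, without changing $G_{x,s}$, so that $s$ is not a jump. Moving $x$ in $x+\mathfrak a_M$ does not change the filtration of $M$. By (F3) it suffices to prove the assertion at a nearby such point. We may therefore assume that $x$ is $t$-generic for $M$.

Put $W=I_{G_{x,t}}(\vartheta_t)$. By Lemma 1(b) and Clifford's theorem, its $G_{x,t+}$-constituents have the form $I(\vartheta')$ with $\vartheta'$ polystable and not cuspidal. By Case 1, Lemma 7 applies to $W$.

Now let $Q\in D(\theta)$. The constituents of $\theta|G_{x,t}$ are $G_{x,s}$-conjugates of $W$. So Lemma 7 shows that $Q$ is $G_{x,0+}$-conjugate to a parabolic containing $M$. By (F4), $Q$ is $x$-opposite to a parabolic containing $M$. ∎

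## 6. Existence of polystable representations

**Proposition 9.** *Let $s\ge0$, and let $V$ be a representation of $G$ containing a polystable representation of some $G_{y,s+}$. Then there are a parabolic $P=MN$, a point $x$ that is $s$-generic for $M$, and a non-zero $M_{x,s}G_{x,s+}$-submodule $W\subset V$ such that*

- *every $G_{x,s+}$-constituent of $W$ is $I(\vartheta)$ for a polystable $\vartheta\in\operatorname{Irr}(M_{x,s+})$;*
- *$W^{G_{x,s+}\cap N}$ is a cuspidal representation of $M_{x,s}$.*

*Proof.* Consider triples $(M,x,\vartheta)$ where $x$ is $s$-generic for $M$, the representation $\vartheta\in\operatorname{Irr}(M_{x,s+})$ is polystable, and $I_{G_{x,s+}}(\vartheta)$ occurs in $V$. There is such a triple with $M=G$. Choose one with $M$ minimal, and choose any $P=MN$.

Put $K=G_{x,s+}$, and let $W$ be the $M_{x,s}$-span of a copy of $I_K(\vartheta)$ in $V$. The first property holds.

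Suppose that $W^{K\cap N}$ has $(M_{x,s}\cap N')$-fixed vectors, where $N'$ is the unipotent radical of a proper parabolic $P'$ of $M$. Put $H_1=M_{x,s+}(M_{x,s}\cap N')$. Choose an $H_1$-constituent $\vartheta_1$ of $W^{K\cap N}$ with such fixed vectors. Choose an $M_{x,s+}$-constituent $\vartheta'$ of $\vartheta_1$ with $P'\in D(\vartheta')$.

Since $\vartheta'$ is polystable, it is $L$-split for some Levi factor $L$ of $P'$. By Lemma 4, $\vartheta'_L$ is polystable. Choose a small $v\in\mathfrak a_L$ with $P(v)\cap M=P'$, such that $x'=x+v$ is $s$-generic for $L$. By (F2) and (F5),
$$M_{x',s+}=H_1,\qquad G_{x',s+}=H_1K.$$
The group $H_1$ has the same $L$- and $\bar N'$-parts as $M_{x,s+}$. Thus $\vartheta_1$ is $L$-split and equals $I_{H_1}(\vartheta'_L)$.

Every $H_1K$-constituent of $W$ is $M$-split, so $I_{H_1K}(\vartheta_1)=I_{G_{x',s+}}(\vartheta'_L)$ occurs in $W$. The triple $(L,x',\vartheta_L')$ contradicts the minimality of $M$. ∎

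**Proposition 10.** *Every irreducible representation $V$ of $G$ contains a polystable representation of some $G_{x,0+}$.*

*Proof.* Let $\Sigma$ be the set of $s\geq0$ such that $V$ contains a polystable representation of some $G_{x,s+}$. By smoothness, $\Sigma$ contains all large $s$. Put $s_0=\inf\Sigma$, and choose $y$ and $r>s_0$ with $V^{G_{y,r}}\neq0$.

*Any polystable $\theta\in\operatorname{Irr}(G_{x,r})$ that occurs in $V$ is trivial.* Indeed, the spaces $V^{G_{gy,r}}$, for $g\in G$, span $V$. So $\theta$ has a vector fixed by some $G_{x,r}\cap G_{gy,r}$. Proposition 5, applied to $\theta$ and the trivial representation of $G_{gy,r}$, gives $\theta=I(1)=1$.

*The infimum is attained.* Take $s_n\to s_0$ and polystable $\theta_n\in\operatorname{Irr}(G_{x_n,s_n+})$ occurring in $V$. Since $G$ acts cocompactly on $\mathcal B(G)$, we may assume $x_n\to x$.

Choose numbers $s_0<t_1<\dots<t_m$, with $t_m\ge r$, that are not jumps at $x$ and such that each $G_{x,t}$ with $s_0<t\le t_m$ is one of the $G_{x,t_i}$. For large $n$ we have $s_n<\min(t_1,r)$, and $G_{x_n,t_i}=G_{x,t_i}$ for all $i$ by (F3).

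The constituents of $\theta_n$ on these groups are balanced at $x_n$, hence at $x$ by (F3). Those on $G_{x,t_m}$ are trivial. So the constituents of $\theta_n$ on $G_{x,t_1}=G_{x,s_0+}$ are polystable at $x$. Thus $s_0\in\Sigma$.

*The infimum is zero.* Suppose $s=s_0>0$, and take $M,x,W$ from Proposition 9. By (F5), $W$ is a $G_{x,s}$-module. Let $\theta$ be one of its constituents. Then $\theta$ is $M$-split, and $\theta_M$ is cuspidal with polystable $M_{x,s+}$-constituents. So $\theta_M$ is polystable, and by Proposition 8 so is $\theta$. But $G_{x,s}=G_{x,(s-\varepsilon)+}$ for small $\varepsilon>0$. This contradicts the definition of $s_0$. ∎

## 7. Jacquet modules, and the proofs of Theorems A and B

Fix $M$ and $x_0\in\mathcal B(M)$. Put $E=x_0+\mathfrak a_M$ and $H=M_{x_0}$. Call an $H$-module *basic* if it is cuspidal and its $M_{x_0,0+}$-constituents are polystable.

The *walls* of $E$ are the zero sets of the affine roots that are non-constant on $E$. The *chambers* are the connected components of their complement. The group $K_c=G_{x,0+}$ is the same for all $x$ in a chamber $c$. Put $J_c=HK_c$. This group fixes the closure of $c$ pointwise.

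Fix $P=MN$. For a representation $V$, define the $H$-module
$$V_c=e_{K_c\cap N}\,e_{K_c\cap\bar N}V.$$

Let $c,d$ be adjacent chambers. The affine roots with gradient in $N$ that vanish on their common wall restrict to positive multiples of one another on $E$. Say that $d$ is *above* $c$ if these roots are positive on $d$. In that case $K_c\cap N\subset K_d\cap N$ and $K_d\cap\bar N\subset K_c\cap\bar N$. So $e_{K_d\cap N}$ maps $V_c$ into $V_d$.

**Lemma 11.** *Let $d$ be above $c$, and let $z$ be an interior point of their common face. Let $V$ be a representation of $G_z$. Then $e_{K_d\cap N}$ is injective on every basic $H$-submodule $R\subset V_c$.*

*Proof.* Take a small normal vector $\nu$ to the wall, with $x=z-\nu\in c$ and $x'=z+\nu\in d$. Let $W$ be the $K_c$-span of $R$. By Lemma 1(e) and Proposition 8, $W$ is a $J_c$-module satisfying the hypotheses of Lemma 7 at $x$, with $s=0$. Its $K_c$-constituents are polystable.

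Suppose the kernel is non-zero. By Lemma 1(e) there is an irreducible $K_c$-submodule $X\subset W$, of class $\theta$ say, with $e_{K_d\cap N}X=0$.

Let $N_1$ be the unipotent radical of $P(\nu)$. Lemma 3 applies to the pair $K_c,K_d$ both for $P$ and for $P(\nu)$. By Lemma 2, the right-hand condition of Lemma 3 is the same in the two cases. Hence
$$e_{K_d\cap N_1}X=0.\tag{1}$$

We claim that
$$e_\theta\,uX=0\quad\text{for all }u\in(K_d\cap N)\smallsetminus K_c.\tag{2}$$
Suppose this fails for $u$, and put $y=u^{-1}x$. Corollary 6 gives a frame $(Q,\bar Q)$ for $(x,y)$ with $e_{G_{y,0+}\cap U_Q}X\ne0$ and $Q\in D(W)$. By Lemma 7, $Q\supset kMk^{-1}$ for some $k\in K_c$. By $(\dagger)$, the point $y_1=k^{-1}y$ lies in $E$, and $k^{-1}Qk=P(y_1-x)$.

Both $k$ and $u$ fix the common face of $c$ and $d$ pointwise. So $y_1=k^{-1}u^{-1}x$ and $x$ are equidistant from every point of that face. Hence $y_1=x$ or $y_1=x'$.

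If $y_1=x$, then $u\in G_x\cap N=K_c\cap N$, which is excluded. If $y_1=x'$, then $k^{-1}Qk=P(\nu)$. Since $kX=X$, conjugating by $k$ gives $e_{K_d\cap N_1}X\neq0$. This contradicts (1), so (2) holds.

Finally take $0\ne w\in X^{K_c\cap N}$. By (2),
$$0=e_\theta\, e_{K_d\cap N}\,w=[K_d\cap N:K_c\cap N]^{-1}w,$$
which is a contradiction. ∎

**Proposition 12.** *Let $V$ be a representation of $G$ and let $c$ be a chamber.*

(a) *Every basic $H$-submodule of $V_c$ injects into $V_N$.*

(b) *Let $C=\mathbb C$, let $\rho\in\operatorname{Irr}(H)$ be basic, and put $\lambda_c=I_{J_c}(\rho)$. Then the natural map*
$$\operatorname{Hom}_{J_c}(\lambda_c,V)=\operatorname{Hom}_H(\rho,V_c)\longrightarrow\operatorname{Hom}_H(\rho,V_N)$$
*is bijective. So is the map $\operatorname{Hom}_H(\rho,V_c)\to\operatorname{Hom}_H(\rho,V_d)$ whenever $d$ is above $c$.*

*Proof.* We may assume $M\neq G$. Choose a ray in $E$ that starts in $c$, has direction $v$ with $P(v)=P$, and meets the walls one at a time. It passes through chambers $c=c_0,c_1,\dots$, each above the previous one. The groups $K_{c_i}\cap N$ increase and exhaust $N$. The groups $K_{c_i}\cap\bar N$ shrink to $1$.

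(a) By repeated use of Lemma 11, each $e_{K_{c_i}\cap N}$ is injective on the given submodule. The kernel of $V\to V_N$ is the union of the kernels of these projectors.

(b) The displayed equality is Lemma 1(a) for $J_c$. If $d$ is above $c$, Lemma 11 gives an injection $\operatorname{Hom}_{J_c}(\lambda_c,V)\to\operatorname{Hom}_{J_d}(\lambda_d,V)$. Applied with $\bar P$, it gives an injection in the other direction. This holds for every representation of $G_z$, and $V$ is a direct sum of finite-dimensional ones. So both maps are bijective.

It remains to prove surjectivity onto $\operatorname{Hom}_H(\rho,V_N)$. Any $H$-map $\rho\to V_N$ lifts to $V$. The image of the lift is fixed by $K_{c_i}\cap\bar N$ for large $i$. Composing with $e_{K_{c_i}\cap N}$ gives a lift with image in $V_{c_i}$. By the previous paragraph, this lift comes from $V_c$. ∎

**Proof of Theorem A.** Let $V$ be irreducible and cuspidal. By Proposition 10 we may apply Proposition 9 with $s=0$. This gives $M$, $x$ and $W$. The space $W^{G_{x,0+}\cap N}$ is a non-zero basic submodule of $V_c$, where $c$ is the chamber of $x$ in $x+\mathfrak a_M$. So $V_N\neq0$ by Proposition 12(a), and therefore $M=G$.

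Thus $W$ is a basic $G_x$-module. Replace $W$ by its $G_{[x]}$-span, which is still basic. Let $e$ be the projector of $V$ onto the sum of the isotypic components of the $G_{x,0+}$-constituents of $W$. It is the identity on $W$.

Let $g\notin G_{[x]}$. If $e\,gW\neq0$, then Corollary 6 gives a frame $(Q,\bar Q)$ for $(x,g^{-1}x)$ with $W^{G_x\cap U_Q}\ne0$. The parabolic $Q$ is proper because $g^{-1}x\notin x+\mathfrak a_G$. This contradicts the cuspidality of $W$. So $e\,gW=0$.

Applying the projectors $geg^{-1}$ shows that the sum $\sum_{g\in G/G_{[x]}}gW$ is direct. It equals $V$ by irreducibility. Hence $V\cong\operatorname{c-Ind}_{G_{[x]}}^GW$, and $W$ is irreducible because $V$ is. ∎

**Proof of Theorem B.** The preceding proof, applied to $M$, gives $\sigma=\operatorname{c-Ind}_{M_{[x_0]}}^MW$ with $W$ basic for $H=M_{x_0}$. Let $\rho$ be an irreducible $H$-submodule of $W$.

Let $M^1$ be the intersection of the kernels of the unramified characters of $M$. Then $M^1\cap M_{[x_0]}=H$, so $\operatorname{c-Ind}_H^{M^1}\rho$ embeds in $\sigma|M^1$. An irreducible representation of $M$ containing $\rho$ therefore shares an $M^1$-constituent with $\sigma$, and so is an unramified twist of $\sigma$. Conversely, every such twist contains $\rho$. Thus $(H,\rho)$ is an $[M,\sigma]_M$-type (compare [BK2, §5]).

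Choose a chamber $c$ and put $(J,\lambda)=(J_c,\lambda_c)$. By Lemma 2 this pair does not depend on $P$. Proposition 12(b) gives the required isomorphism for every $P=MN$.

Hence an irreducible representation $\pi$ of $G$ contains $\lambda$ if and only if some $\pi_N$ has an unramified twist of $\sigma$ as a subquotient. This says exactly that $\pi$ has inertial support $[M,\sigma]_G$. ∎

## 8. The Hecke algebra

Keep $C=\mathbb C$ and the data $M,E,H,\rho$ of the last proof. The group $H$ is the pointwise stabilizer of $E$ in $N_G(M)$. Put
$$\Gamma=\{n\in N_G(M): nE=E,\ {}^n\rho\cong\rho\},\qquad\mathcal W=\Gamma/H.$$
The group $\mathcal W$ acts faithfully and properly on $E$ by isometries, and it permutes the walls. It contains a full lattice of translations, coming from $A_M$.

**Lemma 13.** *For chambers $c,d$ and $g\in G$, the space $\operatorname{Hom}_{J_c\cap{}^gJ_d}({}^g\lambda_d,\lambda_c)$ has dimension $1$ if $g\in J_c\Gamma J_d$, and is zero otherwise. The double cosets $J_cwJ_d$, for $w\in\mathcal W$, are distinct.*

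*Proof.* Suppose the space is non-zero. In $\operatorname{c-Ind}_{J_c}^G\lambda_c$, the ${}^gK_d$-span of $\lambda_c$ then contains a ${}^gK_d$-constituent of ${}^g\lambda_d$. Corollary 6, Lemma 7 and $(\dagger)$ give $gy\in K_cE$ for every $y\in d$.

The closed sets $kE$, for $k\in K_c$, have only finitely many distinct intersections with any bounded set. So, after multiplying $g$ on the left by an element of $K_c$, we may assume that $g$ maps a non-empty open subset of $d$ into $E$.

Let $\mathcal A\supset E$ be an apartment of $M$. The parahoric subgroup of $d$ lies in $J_d$ and acts transitively on the apartments containing $d$. After multiplying $g$ on the right by one of its elements, we have $g\mathcal A=\mathcal A$. Then $gE=E$, the element $g$ normalizes $M$, and ${}^g\lambda_d=I_{J_{gd}}({}^g\rho)$.

Put $d'=gd$. By Lemma 1(c), the dimension formula will follow if every common constituent $\omega$ of $I_{J_c}(\rho)$ and $I_{J_{d'}}({}^g\rho)$ on $J_c\cap J_{d'}$ is $M$-split. This is clear if $M=G$.

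Otherwise choose $x\in c$ and $y\in d'$ such that $P=P(y-x)$ has Levi factor $M$. Let $\omega_0$ be a constituent of $\omega$ on $K_c\cap K_{d'}$. It occurs in $M$-split polystable representations $\theta_x$ of $K_c$ and $\theta_y$ of $K_{d'}$. Proposition 5 gives a frame $(Q,\bar Q)$ for which all three are split.

The pair $(Q,\bar P)$ is also a frame. Indeed, the two corresponding rays overlap in $[x,y]$, so they form a geodesic line, and this line lies in an apartment. Now $\theta_x$ is split for $(Q,\bar P)$, hence so is $\omega_0$ by Lemma 1(c). Applying Lemma 1(c) to $\theta_y$ shows that $\omega_0$ is split for $(P,\bar P)$. So $\omega$ is $M$-split.

Finally suppose $w'\in J_cwJ_d$. For $y\in d$, the points $wy$ and $w'y$ of $E$ are equidistant from every point of $c$. So they are equal, and $w=w'$. ∎

**Proof of Theorem C.** Put $\Pi_c=\operatorname{c-Ind}_{J_c}^G\lambda_c$. We regard morphisms between these modules as operator-valued functions on $G$, composed by convolution. Write $\sim$ for equality up to a non-zero scalar.

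Let $t_{cd}:\Pi_d\to\Pi_c$ be a non-zero morphism supported on $J_cJ_d$. For $w\in\mathcal W$, let $[w]:\Pi_d\to\Pi_{wd}$ be an isomorphism supported on $wJ_d$. By Lemma 13 both are unique up to scalars, and the elements $t_{c,wd}[w]$ form a basis of $\operatorname{Hom}_G(\Pi_d,\Pi_c)$. Also $[w]t_{cd}\sim t_{wc,wd}[w]$ and $[w][w']\sim[ww']$.

*Step 1: minimal galleries.* For adjacent $c,d$, the wall-crossing isomorphism of Proposition 12(b) is natural in $V$. It therefore comes from an isomorphism $\Pi_d\to\Pi_c$. Taking $V=\Pi_c$ shows that this isomorphism is supported on $J_cJ_d$. So $t_{cd}$ is invertible.

Suppose that no wall separates $c'$ from both $c$ and $c''$. Choose $P=P(y-x)$ with Levi factor $M$, where $x\in c$ and $y\in c''$. An affine root that is positive on $c'$ is positive at $x$ or at $y$. Hence $K_{c'}\cap\bar N\subset K_c$ and $K_{c'}\cap N\subset K_{c''}$, and so $J_{c'}\subset J_cJ_{c''}$.

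Comparing supports and using induction along minimal galleries, we find that all $t_{cd}$ are invertible, and that in this situation
$$t_{cc'}t_{c'c''}\sim t_{cc''}.\tag{3}$$

*Step 2: essential walls.* Let $c,c'$ be adjacent across a wall $\mathfrak h$. Call $\mathfrak h$ *essential* if $t_{cc'}t_{c'c}$ is not a scalar.

This does not depend on the pair $c,c'$. Let $d,d'$ be another such pair, with $d$ on the same side as $c$. By (3), $t_{cd}t_{dd'}\sim t_{cc'}t_{c'd'}$ and $t_{c'd'}t_{d'd}\sim t_{c'c}t_{cd}$. Hence
$$t_{cd}\,(t_{dd'}t_{d'd})\sim(t_{cc'}t_{c'c})\,t_{cd}.$$

The support of $t_{cc'}t_{c'c}$ fixes the common face pointwise. So if $\mathfrak h$ is essential, Lemma 13 shows that the reflection in $\mathfrak h$ belongs to $\mathcal W$.

Moreover, (3) holds whenever no *essential* wall separates $c'$ from both $c$ and $c''$. To see this, move from $c'$ to $c''$ along a minimal gallery. Each step either crosses a wall away from $c$, where (3) applies, or crosses an inessential wall towards $c$, where the two crossings cancel.

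*Step 3: the Coxeter group.* The essential walls form a locally finite $\mathcal W$-stable family, which is invariant under a lattice of translations. Their reflections therefore generate an affine Weyl group $\mathcal W_{\rm aff}$, normal in $\mathcal W$. It acts simply transitively on the components of the complement of the essential walls [Bo, Ch. V, §3].

Fix $c$, and let $\Omega\subset\mathcal W$ be the stabilizer of the component containing $c$. Then $\mathcal W=\mathcal W_{\rm aff}\rtimes\Omega$. Let $l(w)$ be the number of essential walls separating $c$ from $wc$. The invertible elements $T_w=t_{c,wc}[w]$ form a basis of $\operatorname{End}_G(\Pi_c)$. By Step 2,
$$T_wT_{w'}\sim T_{ww'}\quad\text{if }l(ww')=l(w)+l(w').\tag{4}$$

*Step 4: quadratic relations.* Let $s$ be a simple reflection. Choose a chamber $d$ in the same component as $c$, with a face on the wall of $s$. By Step 2, $T_s\sim t_{cd}Tt_{cd}^{-1}$, where $T=t_{d,sd}[s]$.

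Choose an interior point $z$ of that face whose stabilizer in $\mathcal W$ is $\{1,s\}$. Then $1$ and $T$ form a basis of $\operatorname{End}_{G_z}(\operatorname{Ind}_{J_d}^{G_z}\lambda_d)$. So this induced representation is a sum $\tau_1\oplus\tau_2$ of two inequivalent irreducibles, say with $\dim\tau_1\le\dim\tau_2$.

The operator $T$ has trace zero, because its support misses $J_d$. Its eigenvalues are therefore proportional to $q_s$ and $-1$, where $q_s=\dim\tau_2/\dim\tau_1$. Since $T^2\sim t_{d,sd}t_{sd,d}$ is not a scalar, $q_s>1$. There is thus a unique scaling of $T_s$ that satisfies a relation
$$(T_s-q_s)(T_s+1)=0\quad\text{with }q_s>1.$$

*Step 5: the presentation.* Suppose $wsw^{-1}=s'$ is simple and $l(ws)>l(w)$. By (4), $T_wT_sT_w^{-1}\sim T_{s'}$. The uniqueness of the scaling forces $T_wT_sT_w^{-1}=T_{s'}$ and $q_s=q_{s'}$.

Taking for $w$ an alternating product of two simple reflections gives the braid relations exactly. Taking $w\in\Omega$ gives the action of $\Omega$. By (4), the $T_\omega$ with $\omega\in\Omega$ span a twisted group algebra $\mathbb C[\Omega,\mu]$. We obtain a homomorphism
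$$\mathcal H(\mathcal W_{\rm aff},q)\rtimes\mathbb C[\Omega,\mu]\to\operatorname{End}_G(\Pi_c).$$
By (4) it sends a basis to a basis, so it is an isomorphism.

*Step 6: the parameters.* Choose $P$ such that $sd$ is above $d$. Up to a common scalar, $T^2$ acts on the two lines $\operatorname{Hom}_H(\rho,(\tau_i)_d)$ by
$$e_{K_d\cap N}\,e_{K_d\cap\bar N}\,e_{K_{sd}\cap\bar N}\,e_{K_{sd}\cap N}.$$
So the two eigenvalues of this operator have ratio $q_s^2$.

Let $\ell\ne p$ be a prime. Identify $\mathbb C$ with $\overline{\mathbb Q}_\ell$, and choose a $G_z$-stable lattice in $\tau_i$. Intersect it with each of the copies of $\rho$ through which the operator passes.

For pro-$p$ groups, reduction modulo $\ell$ is a bijection on irreducible representations, compatible with restriction and with fixed vectors. The reductions of these sublattices are therefore basic. By Lemmas 11 and 1(a) over $\overline{\mathbb F}_\ell$, each of the four maps is injective after reduction. Hence both eigenvalues are $\ell$-adic units. The rational number $q_s$ is thus a unit at every $\ell\neq p$, so it is a power of $p$.

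Finally, the block attached to a type is equivalent to the module category of its Hecke algebra [BK2, §4]. ∎
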